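\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,url}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Ex{\mathbb{E}}
\newcommand\HH{\mathbb{H}}
\newcommand\II{\mathbb{I}}
\renewcommand\Pr{\mathbb{P}}
\newcommand\cA{\mathcal{A}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cY{\mathcal{Y}}
\newcommand\tO{\widetilde{O}}
\newcommand\cok{\operatorname{cok}}
\newcommand\adj{\operatorname{adj}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}

\title{On the kernel and the determinant of random symmetric matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random symmetric $n\times n$ matrices with entries in $\{-1,1\}$ at probabilities far below $2^{-n}$. We prove that the determinant takes each non-zero value with probability at most $(C/\sqrt n)^n$, which is best possible up to the constant $C$. We also prove that, outside an event of probability $(Cn^{-1/4})^n$, the kernel is spanned by vectors with at most $\sqrt n$ non-zero entries, and we obtain an asymptotic expansion of the singularity probability to every exponential order. The proofs rest on an entropy theorem for the cokernel of a random symmetric matrix.
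\end{abstract}

\maketitle

\section{Introduction}

Write $A_n$ for an $n\times n$ matrix of independent uniform signs. Koml\'os~\cite{K} proved that $A_n$ is usually invertible, and Kahn, Koml\'os and Szemer\'edi~\cite{KKS} that it is singular with exponentially small probability. Tikhomirov~\cite{T} found the correct exponential rate, and Hu, Song and Wu~\cite{HSW} recently obtained the asymptotic formula $(2+o(1))n^22^{-n}$. Two well-known predictions concern much smaller probabilities. The first is that short linear dependencies account for the singularity probability to every exponential order (see~\cite{AD}). The second, due to Vu (see~\cite{Vu}), is that $\det(A_n)$ takes each non-zero value with probability at most $n^{-(1/2+o(1))n}$.

We will prove the analogues of both statements for a uniformly random \emph{symmetric} sign matrix $M_n$. For this model, Costello, Tao and Vu~\cite{CTV} were the first to show that the singularity probability tends to zero. Their bound was improved by Nguyen~\cite{N}, Vershynin~\cite{V}, and Ferber and Jain~\cite{FJ}, and then to $\exp(-c\sqrt n)$ by Campos, Mattos, Morris and Morrison~\cite{CMMM}. Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS} proved an exponential bound, and a recent preprint of OpenAI~\cite{OAI} shows that
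$$\Pr\big(\det(M_n)=0\big)=\big(1/2+o(1)\big)^n.$$

Set $\rho_k:=2^{-k}\binom{k}{\lfloor k/2\rfloor}$. By Erd\H{o}s' theorem~\cite{E}, a vector with at least $k$ non-zero entries is orthogonal to a random sign vector with probability at most $\rho_k$. Our first theorem says that, for $k$ up to a small multiple of $\sqrt n$, all such vectors together obey essentially the bound that holds for a single sparse one.

\begin{thm}\label{thm:kernel}
There exists $C>0$ such that the following holds for all sufficiently large $n$ and all $2\le k\le n$. The probability that $\ker(M_n)$ is not spanned by vectors with fewer than $k$ non-zero entries is at most
$$\exp\big(n^{2/3}\big)\rho_k^{\,n}+\big(Cn^{-1/4}\big)^n.$$
\end{thm}

Each term of the singularity probability can therefore be found by a finite computation.

\begin{cor}\label{cor:expansion}
For every $\varepsilon>0$ there are finitely many rational numbers $\lambda_i$ and rational polynomials $p_i$ such that $\Pr(\det(M_n)=0)=\sum_ip_i(n)\lambda_i^n+O(\varepsilon^n)$. The expansion begins
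$$\Pr\big(\det(M_n)=0\big)=\frac{n(n-1)}{2^n}+\frac{64}{9}\binom n4\Big(\frac38\Big)^n+O\Big(e^{o(n)}\Big(\frac5{16}\Big)^n\Big).$$
\end{cor}

For non-zero values of the determinant we obtain the optimal super-exponential rate.

\begin{thm}\label{thm:det}
There exists $C>0$ such that, for every $n$ and every $x\ne0$,
$$\Pr\big(\det(M_n)=x\big)\le\bigg(\frac C{\sqrt n}\bigg)^n.$$
\end{thm}

Only the value of $C$ can be improved here, since $M_n$ is usually invertible and $|\det(M_n)|\le n^{n/2}$. We do not expect the exponent $1/4$ in Theorem~\ref{thm:kernel} to be optimal.

Both theorems come from a statement about cokernels. Given an $a\times a$ integer matrix $Q$, write $\cok(Q):=\Z^a/Q\Z^a$. Let $W[a]$ denote the top-left $a\times a$ submatrix of $W$, and set
$$\ell:=\lfloor n^{0.99}\rfloor\qquad\text{and}\qquad\cN:=\big\{n-i\ell:0\le i\le(\log n)^6\big\}.$$
Consider a symmetric $n\times n$ matrix $W$ with off-diagonal entries in $\{0,1\}$ and diagonal entries in $\{0,\ldots,n^2+1\}$. We call $W$ \emph{regular} if, for every $a\in\cN$, the least singular value of $W[a]$ is at least $n^{-7}$, and $\cok(W[a])$ has order at least $(\sqrt n/6)^n$ and is generated by at most $n^{0.82}$ elements. Finally, let
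$$\cR_L(W):=\big\{y\in\Z^L:(0,y)\in W\Z^n\big\}$$
be the lattice of relations between the last $L$ basis vectors in $\cok(W)$. We write $\HH$ for Shannon entropy and $\II$ for mutual information, using natural logarithms.

\begin{thm}\label{thm:entropy}
Let $n$ be sufficiently large, and let $W$ be a random regular matrix, with any distribution such that $\HH(W)\ge\binom n2\log2-n^{3/2}$. Then there exists an integer $L$, with $\ell\log n\le L\le\ell(\log n)^4$, such that
$$\HH\big(\cR_L(W)\big)\ge L\Big(\frac n2\log n-O(n)\Big).$$
\end{thm}

To interpret this bound, note that $L$ independent uniform elements of a group of order $n^{n/2}$ have entropy $L\cdot\frac n2\log n$. The theorem says that the basis vectors behave almost as well, even though the corresponding $L$ rows of $W$ contain only $O(Ln)$ bits.

We will use the natural pairing on the cokernel of a symmetric matrix. This pairing is also central in~\cite{OAI}, which exploits the fact that a column creating a singularity is isotropic. We borrow from~\cite{OAI} three elementary steps, indicated below. Our entropy inequalities come from sumset theory~\cite{GGMT,KV,Tao}, and our anticoncentration estimates use the Fourier method of Hal\'asz~\cite{H} and the decoupling lemma of~\cite{CTV}.

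Section~\ref{sec:overview} reduces Theorems~\ref{thm:kernel} and~\ref{thm:det} to three lemmas and outlines the argument. Theorem~\ref{thm:entropy} is proved in Section~\ref{sec:entropy} and applied in Section~\ref{sec:apply}. The appendices contain the more routine estimates and the proof of Corollary~\ref{cor:expansion}.

\section{An overview of the proof}\label{sec:overview}

Throughout, $n$ is sufficiently large, $c$ and $C$ are positive absolute constants, and $\tO$ hides a fixed power of $\log n$. We write $\|\theta\|$ for the largest distance from an entry of $\theta$ to $\Z$, and $|\cdot|_p$ for the usual norms. Singular values are listed in increasing order, $\sigma_1\le\sigma_2\le\cdots$.

We will mostly work with a uniformly random symmetric matrix $B_n$ with entries in $\{0,1\}$. Say that a symmetric matrix $B\in\{0,1\}^{n\times n}$ is \emph{typical} if the following hold.
\begin{itemize}
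\item[(T1)] Every principal submatrix $Q$ of size at least $n/2$ has corank at most $n^{0.6}$ modulo every prime.
\item[(T2)] Every such $Q$ satisfies $\sigma_j(Q)\ge j/(2\sqrt n)$ for all $j\ge n^{0.81}$.
\item[(T3)] There is a set $E\subset[n]$, with $|E|\le(\log n)^2$, such that $\|B\theta\|\ge\|\theta\|/10$ whenever $\theta\in\R^n$ vanishes on $E$ and has at most $n^{0.995}$ non-zero entries.
\end{itemize}
A non-zero vector $v\in\Z^n$ is \emph{small} if $|v|_\infty\le\exp(n^{0.1})$. A typical matrix is \emph{unstructured} if it has rank at least $n-1$ and no small kernel vector. Let $S_x$ be the set of unstructured matrices with determinant $x$. Our main task is to prove the following lemma.

\begin{lemma}\label{lem:main}
We have $\Pr(B_n\in S_0)\le(Cn^{-1/4})^n$, and $\Pr(B_n\in S_x)\le(Cn^{-1/2})^n$ for all $x\ne0$.
\end{lemma}

The next two lemmas are proved in Appendix~\ref{app:typical}.

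\begin{lemma}\label{lem:typical}
$B_n$ is typical with probability at least $1-n^{-n}$.
\end{lemma}

\begin{lemma}\label{lem:small}
The probability that $B_n$ is typical and has a small kernel vector with at least $\sqrt n$ non-zero entries is at most $(Cn^{-1/4})^n$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:kernel} and~\ref{thm:det}, assuming Lemmas~\ref{lem:main}--\ref{lem:small}]
The reductions to $B_n$ and to corank one are as in~\cite{OAI}. Multiply $M=M_{n+1}$ by its top-left entry, and conjugate by a diagonal sign matrix so that the first row consists of ones. The Schur complement of the top-left entry is then distributed as $-2B_n$. Under this coupling $|\det(M)|=2^n|\det(B_n)|$, and up to the signs of the coordinates, the kernel vectors of $M$ are the vectors $(-\sum_iv_i,v)$ with $v\in\ker(B_n)$. Since every invertible typical matrix is unstructured, Theorem~\ref{thm:det} follows from Lemmas~\ref{lem:main} and~\ref{lem:typical}.

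Next, let $\pi$ be the probability that $\ker(M)$ is a line, spanned by a vector with at least $k$ non-zero entries. By the three lemmas, outside an event of probability $(Cn^{-1/4})^n$ this line corresponds to a small vector with fewer than $\sqrt n$ non-zero entries. There are $\exp(\tO(n^{0.6}))$ such lines. By considering the rows outside its support, we see that each lies in $\ker(M)$ with probability at most $\rho_k^{n-\sqrt n}$. Hence
$$\pi\le\exp\big(\tO(n^{0.6})\big)\rho_k^{\,n+1}+\big(Cn^{-1/4}\big)^n.$$

Finally, let $V$ be the span of the kernel vectors of $M$ with fewer than $k$ non-zero entries, and suppose that $V\ne\ker(M)$. By Lemma~\ref{lem:typical} we may assume that $d:=\dim\ker(M)\le n^{0.6}$. Choose a set $J$ of $d-1$ coordinates that are linearly independent on $\ker(M)$ and separate the points of $V$, and flip the diagonal entries indexed by $J$. Call the result $M+D$. If $(M+D)w=0$, then $u^TDw=0$ for all $u\in\ker(M)$, so $w_J=0$. Thus $\ker(M+D)=\{w\in\ker(M):w_J=0\}$, which is a line not contained in $V$. There are $\exp(\tO(n^{0.6}))$ choices of $J$, so Theorem~\ref{thm:kernel} follows from the bound on $\pi$.
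\end{proof}

\subsection{Cokernels and their pairings}\label{sec:pairing}

If $Q$ is an invertible symmetric $a\times a$ integer matrix, then $\cok(Q)$ has order $|\det(Q)|$ and carries the non-degenerate pairing
$$\langle y,z\rangle:=y^TQ^{-1}z\pmod 1.$$
Fix one representative of each isomorphism class of finite abelian groups with a pairing. For each $Q$, fix a surjection $\phi_Q\colon\Z^a\to G_Q$ that identifies $\cok(Q)$ with its representative.

We write $G[m]$ for the subgroup of $G$ killed by $m$. If $G$ is generated by $r$ elements, then so is each of its subgroups, $|G[m]|\le|m|^r$ for $m\ne0$, and $G$ carries at most $|G|^r$ pairings. In particular, as $W$ ranges over regular matrices and $a\in\cN$, the group $G_{W[a]}$ has order $n^{O(n)}$ and takes at most $\exp(\tO(n^{1.82}))$ values.

\subsection{An outline of the proof of Theorem~\ref{thm:entropy}}

Suppose that we extend a symmetric matrix by $L$ rows and columns. The Schur complement of the old matrix records the pairings of the new columns in the old cokernel. Its inverse records the pairings of the new basis vectors in the new cokernel. These two $L$-tuples therefore have almost the same entropy.

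On the other hand, a column is a random sum of basis vectors, and taking sums increases entropy unless the summands are concentrated on an approximate subgroup. An approximate subgroup that contains many $0/1$ vectors must be almost the whole cokernel, since $O(\log n)$ such vectors, used as binary digits, give a nearly uniform element. So, as we slide a window of $L$ indices along the diagonal, the entropy must grow until it is nearly maximal.

\subsection{An outline of the proof of Lemma~\ref{lem:main}}

Suppose that $S_x$ has density $e^{-\Delta}$, and let $B\in S_x$. We describe the last $L$ basis vectors of the cokernel one at a time. For the $j$th vector, we resample the last $j\times j$ corner of $B$ within $S_x$. The new corner reveals at most $\Delta$ units of information about $B$. The fact that the new matrix has determinant $x$ is a quadratic equation for the $j$th vector, and we will show that it has $e^{O(n)}$ solutions if $x\ne0$, and $n^{n/4}e^{O(n)}$ if $x=0$. Since each vector has entropy about $\frac n2\log n$, this forces $\Delta$ to be large.

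\section{Proof of the entropy theorem}\label{sec:entropy}

We begin with a general inequality. Its first half is the entropic Balog--Szemer\'edi--Gowers lemma~\cite{Tao}, with the proof from~\cite{GGMT}. Its second half is modelled on Bukh's bound for sums of dilates~\cite{Bu}.

\begin{lemma}\label{lem:dilates}
Let $V$ and $Y$ be random elements of a finite abelian group. Set $V':=V+Y$ and
$$\sigma_0:=2\HH(V')-\HH(V)-\HH(Y)+3\,\II(V;Y).$$
Then $\sigma_0\ge0$. Moreover, if $S,V_1,\ldots,V_k$ are random variables such that each pair $(V_t,S)$ is distributed as $(V,V')$, then
$$\HH\Big(\sum_{t=1}^k2^{t-1}V_t\,\Big|\,S\Big)\le\HH(V)+8k\sigma_0.$$
\end{lemma}

\begin{proof}
Let $(\bar V,\bar Y)$ be a copy of $(V,Y)$ that is conditionally independent given $V'$, and set $Z:=V-\bar Y=\bar V-Y$. By submodularity,
$$\HH(Z)\le\HH(Z,V)+\HH(Z,Y)-\HH(Z,V,Y).$$
The first two terms are each at most $\HH(V)+\HH(Y)$, and the third equals $2\HH(V,Y)-\HH(V')$. Hence $\HH(Z)\le\HH(V')+2\,\II(V;Y)$. Since $Z=V+\bar V-V'$, it follows that
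\begin{equation}\label{eq:bsg}
0\le\HH(V+\bar V\mid V')-\HH(V\mid V')\le\sigma_0.
\end{equation}

Now condition on a value of $S$, so that the $V_t$ have a common distribution. Let $X,X'$ be independent with this distribution, and set $\delta:=\HH(X+X')-\HH(X)$. For independent $A$ and $N$, define $[A]_N:=\HH(A+N)-\HH(N)=\II(A;A+N)$, and write $[A]:=[A]_X$. Adding independent noise cannot increase mutual information, so $[A]_{N+X}\le[A]_N$; this is the inequality of~\cite{KV}. Consequently
$$[A]\le[A]_N+[N]\qquad\text{and}\qquad[X+X']\le2\delta.$$
If $A$ and $B$ are arbitrarily dependent, and independent of $(X,X')$, then for $m\in\{1,2\}$
$$[A+mB]_{X+mX'}\le\II\big(A,B\,;\,A+X,B+X'\big)\le[A]+[B].$$
Therefore $[A+mB]\le[A]+[B]+[X+mX']$. Two applications with $m=1$ give $[2X']\le4\delta$ and $[X+2X']\le7\delta$. Induction with $m=2$ then gives $[\sum_t2^{t-1}V_t]\le8k\delta$. Finally, $\HH(A)\le\HH(X)+[A]$ for every $A$, and the average of $\delta$ over $S$ is at most $\sigma_0$, by~\eqref{eq:bsg}.
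\end{proof}

For the rest of the section, let $W$ be as in Theorem~\ref{thm:entropy}. Write $\phi_a:=\phi_{W[a]}$ and $G_a:=G_{W[a]}$, and let $\cA:=(G_a)_{a\in\cN}$, so that $\HH(\cA)=\tO(n^{1.82})$. \emph{All entropies in the rest of this section are conditional on $\cA$.} We write $\approx$, $\lesssim$ and $\gtrsim$ for relations that hold up to an additive error of $\tO(\ell^2)$. The assumption on $\HH(W)$ implies that any set $X$ of $m$ entries above the diagonal satisfies
\begin{equation}\label{eq:deficit}
\HH\big(X\mid\text{all other entries on and above the diagonal}\big)\ge m\log2-\tO(n^{1.82}).
\end{equation}

Given $a\le b$ in $\cN$, define the lattice
$$\Lambda(a,b):=\big\{(w_{(a,b]},z_{(a,b]}):w\in\Z^b,\ z=W[b]w,\ z_{[a]}=0\big\},$$
and set $h(a,b):=\HH(\Lambda(a,b))$. Given also $m\in\cN$ with $a\le m\le b$, let $T$ be the $m\times(b-a)$ matrix whose columns are the basis vectors $e_i$ for $a<i\le m$, followed by the columns of $W$ indexed by $(m,b]$, truncated to their first $m$ entries. Define
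$$F_m(a,b):=\phi_m(T)\in G_m^{\,b-a}\qquad\text{and}\qquad\cR_m(a,b):=\big\{y\in\Z^{b-a}:Ty\in W[m]\Z^m\big\}.$$
The next lemma allows us to exchange columns for basis vectors.

\begin{lemma}\label{lem:window}
For all $a\le m\le b$ in $\cN$, we have $h(a,b)\approx\HH(\cR_m(a,b))\approx\HH(F_m(a,b))$.
\end{lemma}

\begin{proof}
We show that each of $\Lambda$, $\cR_m$ and $F_m$ determines the next, cyclically, up to $\exp(\tO(\ell^2))$ possibilities. For $w$ and $z$ as in the definition of $\Lambda$, put $y:=(z_{(a,m]},-w_{(m,b]})$. The first $m$ equations of $z=W[b]w$ say exactly that
\begin{equation}\label{eq:window}
W[m]\,w_{[m]}=Ty.
\end{equation}
Thus $\cR_m$ is the set of all such $y$, and is determined by $\Lambda$.

Next, $F_m$ is an embedding of $\Z^{b-a}/\cR_m$ into $G_m$. Subgroups of $G_m$ are generated by at most $n^{0.82}$ elements, so there are at most $\exp(\tO(n^{1.82}))$ such embeddings.

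Finally, $F_m$ determines $\cR_m$, and also determines $T^TW[m]^{-1}T$ modulo $1$. The entries of this matrix have size $n^{O(1)}$. There are therefore $\exp(\tO(\ell^2))$ choices for it and for the submatrix of $W$ on $(m,b]$. By~\eqref{eq:window}, these two matrices express $w_{(a,m]}$ and $z_{(m,b]}$ in terms of $y\in\cR_m$, and so determine $\Lambda$.
\end{proof}

Now suppose that $a\le b$ and that $a-\ell,b+\ell\in\cN$. Write
$$F_a(a-\ell,b+\ell)=(U,Z,V),$$
where $U\in G_a^\ell$ comes from the basis vectors indexed by $(a-\ell,a]$, where $Z=F_a(a,b)$, and where $V\in G_a^\ell$ comes from the columns indexed by $(b,b+\ell]$. Define
$$u:=\HH(U\mid Z),\qquad w:=\HH(V\mid Z),\qquad\iota:=\II(U;V\mid Z),\qquad\sigma:=w-u+3\iota.$$
The following lemma is the key step: either $\sigma$ is large, or $u$ is nearly maximal.

\begin{lemma}\label{lem:step}
Set $D:=n\log(\sqrt n/6)$ and $k:=\lceil4\log_2n\rceil$. Then $\sigma\gtrsim0$ and $u\gtrsim\ell D-10k\sigma$.
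\end{lemma}

\begin{proof}
Form $W'$ by resampling the block $(a-\ell,a]\times(b,b+\ell]$ of $W$, together with its transpose, conditionally on $\cA$ and on all other entries. Let $E$ be the new block minus the old one, so that $\HH(E)\approx0$. Since $W'[b]=W[b]$, resampling leaves $U$ and $Z$ unchanged and replaces $V$ by
$$V'=V+UE.$$
Moreover, $(V',Z,\cA)$ is distributed as $(V,Z,\cA)$.

We claim that $\HH(U\mid UE,E)\approx0$. Let $j$ be the corank of $E$. Given the old block, at most $4^\ell2^{\ell^2-j^2}$ new blocks give corank $j$, since the $j\times j$ block complementary to a largest invertible submatrix is determined by the other entries. By~\eqref{eq:deficit}, it follows that $\Ex[j^2]=\tO(n^{1.82})$. The non-zero invariant factors of $E$ have product at most $\ell!$, so the kernel of $E$ on $G_a^\ell$ has size at most $|G_a|^j(\ell!)^{n^{0.82}}$. The expected logarithm of this is $\tO(n^{1.91})$, which proves the claim.

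Set $\Xi:=(Z,E)$ and $Y:=UE$. By the claim, and since $\HH(E)\approx0$,
$$\HH(V\mid\Xi)\approx\HH(V'\mid\Xi)\approx w,\qquad\HH(Y\mid\Xi)\approx u,\qquad\II(V;Y\mid\Xi)\lesssim\iota.$$
We apply Lemma~\ref{lem:dilates} conditionally on $\Xi$ and $\cA$. The average value of $\sigma_0$ is $\lesssim\sigma$, so $\sigma\gtrsim0$. We also have
\begin{equation}\label{eq:leak}
\II(V;V'\mid\Xi)=\HH(V'\mid\Xi)-\HH(Y\mid V,\Xi)\lesssim w-u+\iota\le\sigma.
\end{equation}

Let $X$ be the block $[a]\times(b,b+\ell]$ of $W$, so that $V=\phi_a(X)$. Draw $S$ from the conditional distribution of $V'$ given $(V,\Xi,\cA)$, and otherwise independently of $W$. Since $Z$ is a function of $W[b]$, it follows from~\eqref{eq:deficit} and~\eqref{eq:leak} that
$$\HH\big(X\mid W[a],S,\Xi\big)\gtrsim a\ell\log2-\sigma.$$
Let $X_1,\ldots,X_k$ be conditionally independent copies of $X$ given $(W[a],S,\Xi,\cA)$, and set $X^*:=\sum_t2^{t-1}X_t$. Since $X^*$ determines its binary digits, its conditional entropy is $\gtrsim k(a\ell\log2-\sigma)$.

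A coset of $W[a]\Z^a$ has at most $(2^k+2n^2)^a/|G_a|\le2^{ka+1}e^{-D}$ points in $[0,2^k)^a$, as one sees by placing a fundamental parallelepiped at each of them. Applying this to each column of $X^*$, we obtain
$$\HH\big(\phi_a(X^*)\mid W[a],S,\Xi\big)\gtrsim\ell D-k\sigma.$$
On the other hand, Lemma~\ref{lem:dilates} with $V_t:=\phi_a(X_t)$ gives $\HH(\phi_a(X^*)\mid S,\Xi)\lesssim w+8k\sigma$. Since $w\le u+\sigma$, the lemma follows.
\end{proof}

It remains to average over the position and the length of the window.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Set $R:=\lceil(\log n)^3\rceil$, $P:=\lceil(\log n)^5\rceil$ and $\mu:=\ell n\log n$. We use the subscript $(j,s)$ for the window with $b=n-j\ell$ and $a=b-s\ell$. For $1\le j\le P$ and $0\le s\le R$, Lemma~\ref{lem:window} gives
$$u_{j,s}\approx h_{j,s+1}-h_{j,s},\qquad w_{j,s}-u_{j,s}\approx h_{j-1,s+1}-h_{j,s+1},\qquad\iota_{j,s}\approx w_{j,s}-w_{j,s+1}.$$
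We will add only $\tO(1)$ such relations, so the errors total $\tO(\ell^2)=o(\mu)$. Since $w_{j,s}=O(\mu)$ and $h_{j,s}=O(s\mu)$, telescoping gives
\begin{equation}\label{eq:telescope}
\sum_{s<R}\iota_{j,s}=O(\mu)\qquad\text{and}\qquad\sum_{j=1}^P(w_{j,s}-u_{j,s})\le O(R\mu).
\end{equation}
Hence some $j\le P$ satisfies $\sum_{s<R}\sigma_{j,s}\le O(\mu+R^2\mu/P)=O(\mu\log n)$. For this $j$, both parts of Lemma~\ref{lem:step} together give
$$h_{j,s}\ge s\ell D-O\big(\mu(\log n)^2\big)\qquad\text{for all }s\le R.$$
By the first part of~\eqref{eq:telescope}, we may choose $s\in[R/2,R]$ with $\sum_{i=1}^P\iota_{i,s-1}=O(\mu(\log n)^2)$. Since $\sigma_{i,s-1}\gtrsim0$, we have
$$h_{0,s}-h_{j,s}\approx\sum_{i=1}^j(w_{i,s-1}-u_{i,s-1})\ge-O\big(\mu(\log n)^2\big).$$
Set $L:=s\ell$. Then $\mu(\log n)^2=O(Ln)$, so $h_{0,s}\ge LD-O(Ln)$. Finally, $\HH(\cR_L(W))\approx h_{0,s}$ by Lemma~\ref{lem:window} with $m=b=n$, and removing the conditioning on $\cA$ can only increase the entropy.
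\end{proof}

\section{Applying the entropy theorem}\label{sec:apply}

In this section we prove Lemma~\ref{lem:main}. A typical matrix need not be regular, so we first adjust a few diagonal entries.

\begin{lemma}\label{lem:regularise}
Let $\mathcal Q$ be a family of at most $(\log n)^7$ principal submatrices of a symmetric $0/1$ matrix, each of size between $n/2$ and $n$ and satisfying the bounds in \textup{(T1)} and \textup{(T2)}. There exist a set $J$ of $\tO(n^{0.81})$ indices and an integer $0\le t\le n^2$ with the following property. If $\Pi$ is the coordinate projection onto $J$, then for each $Q\in\mathcal Q$ the group $\cok(Q+t\Pi)$ is generated by at most $n^{0.82}$ elements, and
$$\sigma_1(Q+t\Pi)\ge n^{-7},\qquad\sigma_j(Q+t\Pi)\ge\frac{j-|J|}{2\sqrt n}\quad\text{for all }j\ge n^{0.82}.$$
\end{lemma}

\begin{proof}
For each $Q$, the eigenvectors with eigenvalues in $[-1,1]$ span a space of dimension at most $n^{0.81}$. Put into $J$ the coordinates of a largest maximal minor of a basis of this space. By Cramer's rule, $|w|_2\le n|w_J|_2$ on the space, and hence $|w|_2\le n|w_J|_2+(n+1)|Qw|_2$ for every vector $w$. For real $0\le t\le n^2$, this gives
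$$|w|_2\le2n^3|w_J|_2+2n|(Q+t\Pi)w|_2.$$
The eigenvalues of $Q+t\Pi$ form analytic branches with derivative $|w_J|_2^2$, where $w$ is a unit eigenvector. Each branch is thus non-decreasing, and has derivative at least $n^{-6}/16$ while its absolute value is at most $1/(4n)$. It therefore lies in $[-n^{-7},n^{-7}]$ for at most one integer $t$. There are fewer than $n^2$ branches in total, so some $t$ works for all of them. The other two claims hold because $t\Pi$ has rank at most $|J|$.
\end{proof}

Fix $x$, let $B$ be uniform on $S_x$, and set $\Delta:=-\log\Pr(B_n\in S_x)$. We may assume that $\Delta\le n\log n$. Apply Lemma~\ref{lem:regularise} to $\{B[a]:a\in\cN\}$, and set $W:=B+t\Pi$. Multiplying the bounds on the singular values gives $|\det(W[a])|\ge(\sqrt n/2e)^ne^{-o(n)}$, so $W$ is regular. Since $\HH(W)\ge\HH(B)-n$, Theorem~\ref{thm:entropy} applies. Fix the resulting $L$, and for $j\le L$ set
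$$I_j:=(n-j,n]\qquad\text{and}\qquad g_j:=\phi_W(e_{n-j+1}).$$

Choose at most $n^{0.82}$ integer vectors, with entries of size $n^{O(1)}$, that generate $\cok(W)$. Let $T_j$ be the matrix whose columns are these vectors, followed by the basis vectors indexed by $J$ and by $I_j$. Let $\cY$ record the following data:
\begin{itemize}
\item $J$, $t$, $G_W$ and $\phi_W(T_0)$;
\item the entries of $B$ in $I_L\times I_L$;
\item the integer parts of the entries of $T_L^TW^{-1}T_L$.
\end{itemize}
All choices are made as functions of $B$, and $\HH(\cY)=\tO(\ell^2)$. Since $\cY,g_1,\ldots,g_L$ determine $\cR_L(W)$, we have
\begin{equation}\label{eq:lower}
\sum_{j=1}^L\HH\big(g_j\mid\cY,g_1,\ldots,g_{j-1}\big)\ge L\Big(\frac n2\log n-O(n)\Big).
\end{equation}
We will bound most of the summands from above by $\Delta$ plus the logarithm of the number of solutions of a quadratic equation.

\subsection{Solving the equation}

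Let $N$ be an unstructured matrix, so that $\adj(N)\ne0$. Let $A$ be $\adj(N)$ divided by the greatest common divisor of its entries, and write $|A|_\infty$ for the largest absolute value of an entry. Define $q\in\Z$ by $NA=qI$, and let $\cT$ be the torsion subgroup of $\cok(N)$. If $N$ is invertible, then $|q|$ is the exponent of $\cT$. Otherwise $q=0$ and $A=\pm vv^T$, where $v$ is a primitive kernel vector.

Given $i\in[n]$ and $y\in\{-1,0,1\}^n$, set $a:=y^TAy-y_iq$. We say that $y$ is \emph{good} for $(N,i)$ if
\begin{equation}\label{eq:good}
|a|\ge\exp(-n^{0.1})\,|A|_\infty\qquad\text{and}\qquad|\cT[a]|\le e^n.
\end{equation}

\begin{lemma}\label{lem:decode}
Let $j\le L$ and $i:=n-j+1$. Consider the pairs $B,N\in S_x$ that agree outside $I_j\times I_j$, and for which $y:=(N-B)e_i$ is good for $(N,i)$. Given $\cY,g_1,\ldots,g_{j-1}$ and the entries of $N$ in $I_j\times I_j$, the number of possible values of $g_j$ is at most
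$$\Omega:=\begin{cases}e^{Cn}&\text{if }x\ne0,\\ e^{Cn}n^{n/4}&\text{if }x=0.\end{cases}$$
\end{lemma}

\begin{proof}
Let $N'$ be obtained from $N$ by replacing its $i$th row and column by those of $B$. Set $y':=y-y_ie_i$, and define
$$K:=\begin{pmatrix}N'&y'\\y'^T&y_i\end{pmatrix},\qquad\widehat K:=\begin{pmatrix}N&y\\y^T&y_i\end{pmatrix},\qquad U:=\begin{pmatrix}I&0\\e_i^T&1\end{pmatrix},\qquad z:=\begin{pmatrix}-e_i\\1\end{pmatrix}.$$
Then $\widehat K=U^TKU$ and $U^Tz=e_{n+1}$. The determinant $\det(K)=y_i\det(N)-y^T\adj(N)y$ is a non-zero multiple of $a$, and has absolute value at most $(n+1)^{(n+1)/2}$. Moreover,
\begin{equation}\label{eq:solve}
\widehat K^{-1}e_{n+1}=\frac1a\begin{pmatrix}Ay\\-q\end{pmatrix}.
\end{equation}

\smallskip\noindent\emph{Step 1: the cokernel of $K$ is known.}
Let $K_0:=W\oplus(1)$ and $T:=T_{j-1}\oplus(1)$. The given data determine $\Gamma_0:=T^TK_0^{-1}T$. They also determine an integer matrix $F$, with entries of size $n^{O(1)}$, such that $K=K_0+TFT^T$. The matrix $I+\Gamma_0F$ has determinant $\det(K)/\det(K_0)\ne0$. Setting
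$$\Gamma:=T^TK^{-1}T,\qquad\xi:=T^TK^{-1}z,\qquad\xi_0:=T^TK_0^{-1}z,$$
we obtain from the resolvent identity that
\begin{equation}\label{eq:resolvent}
\Gamma=(I+\Gamma_0F)^{-1}\Gamma_0,\qquad\xi=\xi_0-\Gamma F\xi_0,\qquad\xi_0=(I+\Gamma_0F)\xi.
\end{equation}
The columns of $T$ generate $\cok(K_0)$, and hence also generate $\cK:=\cok(K)$. Since the pairing is non-degenerate, $\Gamma$ determines the relations between these generators. Thus $\cK$, its pairing and its generators are all known. The vector $\xi_0$ lists the pairings of $-g_j$ with a generating set of $G_W$. By~\eqref{eq:resolvent}, it therefore suffices to count the possible values of $\xi$.

\smallskip\noindent\emph{Step 2: counting $\xi$ modulo $1$.}
This amounts to counting the possible classes $\zeta\in\cK$ of $z$. Let $\tau$ denote the divisor function, and recall that $\tau(m)=e^{O(n)}$ for $1\le|m|\le n^n$. Since $a$ divides $|\cK|$, and either $q=x=0$ or $q$ divides $x\ne0$, we may fix $a$ and $q$ at a cost of $e^{O(n)}$. By~\eqref{eq:solve}, every possible class $\zeta'$ then satisfies
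\begin{equation}\label{eq:class}
a\zeta'=0\qquad\text{and}\qquad\langle\zeta',\zeta'\rangle=-q/a.
\end{equation}
Fix one pair $(B,N)$ with these data, and let $\zeta$ be its class. Deleting the last row of $\widehat K$ shows that
\begin{equation}\label{eq:quotient}
\cK/\Z\zeta\cong\Z^n/(N\Z^n+\Z y).
\end{equation}

Suppose first that $x\ne0$, and set $g:=\gcd(a,q)\le|\cT[a]|\le e^n$. The group~\eqref{eq:quotient} is a quotient of $\cT$. Hence $|\cK[g]|\le g|\cT[g]|\le e^{2n}$, and each solution of~\eqref{eq:class} satisfies $g\zeta'=s\zeta$ for some $s\in\Z/a\Z$. Comparing self-pairings gives $(s-g)(s+g)\equiv0$ modulo $a':=|a|/g$. Thus for some divisor $d$ of $a'$ we have $s\equiv g\pmod d$ and $s\equiv-g\pmod{a'/d}$, and then $\gcd(d,a'/d)$ divides $2g$. There are therefore at most $2g^2\tau(a)$ choices of $s$, and at most $|\cK[g]|$ choices of $\zeta'$ for each. The total is $e^{O(n)}$.

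Suppose next that $x=0$, and set $b:=|v\cdot y|$, so that $b^2=|a|\le|\cK|$. By~\eqref{eq:solve}, $\zeta$ has order $b$, and its pairing with the class of $w\in\Z^n$ in~\eqref{eq:quotient} is $(v\cdot w)/(v\cdot y)$. Therefore
$$\zeta^\perp/\Z\zeta\cong(v^\perp\cap\Z^n)/N\Z^n=\cT.$$
For each $m\in\Z/b\Z$, the solutions of~\eqref{eq:class} with $\langle\zeta,\zeta'\rangle=m/b$ thus lie in at most $|\cT[a]|\le e^n$ cosets of $\Z\zeta$. If $\zeta'$ and $\zeta'+s\zeta$ are two of them, then $2sm\equiv0\pmod b$. The number of solutions is consequently at most
$$e^n\sum_{m=1}^b\gcd(2m,b)\le2e^n\,b\,\tau(b)\le e^{O(n)}n^{n/4}.$$

\smallskip\noindent\emph{Step 3: counting the integer parts.}
By (T2), applied to $N$, at most $n^{0.81}+2$ singular values of $\widehat K$ are less than $1$. So all but that many singular values of $\Gamma$ are at most $n^{O(1)}$. Since $|\xi_0|_2\le n^{O(1)}$, it follows from~\eqref{eq:resolvent} that $\xi$ lies within distance $n^{O(1)}$ of a known subspace of dimension at most $n^{0.81}+2$. Also $|\xi|_2\le\exp(2n^{0.1})$, by~\eqref{eq:good} and~\eqref{eq:solve}. Thus $\xi$ lies in one of $\exp(O(n^{0.91}))$ balls of radius $n^{O(1)}$. As $\xi$ has $\tO(\ell)$ coordinates, each residue modulo $1$ allows only $e^{o(n)}$ values of $\xi$.
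\end{proof}

\subsection{Most vectors are good}

In this subsection, fix an unstructured matrix $N$, an index $i$, and $n^{-0.01}/3\le\gamma\le n^{-0.009}$. Let $y$ be a random vector in which $y_i\in\{-1,0,1\}$ is fixed, and each other coordinate independently equals a prescribed sign with probability $\gamma$, and is zero otherwise.

\begin{lemma}\label{lem:good}
The vector $y$ is good for $(N,i)$ with probability at least $1-\exp(-n^{0.03})$.
\end{lemma}

We first prove a linear inverse statement, and then deduce a quadratic one.

\begin{lemma}\label{lem:linear}
Let $d\in\{-1,0,1\}^n$ have independent symmetric coordinates. Suppose that $d$ vanishes on a set $P$ with $|P|\le n^{0.992}$, and that each other coordinate is non-zero with probability between $n^{-0.02}$ and $1/2$. Let $\exp(-n^{0.09})\le\beta\le\exp(-n^{0.01})$ and $\eta>0$. If $\theta\in\R^n$ satisfies
$$\|N\theta\|\le\eta\qquad\text{and}\qquad\Pr\big(\|d\cdot\theta\|\le\eta\big)\ge\beta,$$
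then $\|m\theta\|\le\beta^{-200}\eta$ for some integer $1\le m\le\beta^{-200}$.
\end{lemma}

\begin{proof}
Set $H:=\beta^{-50}$; we may assume that $\eta\le H^{-4}$. Let $f(m):=\sum_{j\notin P}\|m\theta_j\|^2$. Majorising by a Fej\'er kernel gives
$$\beta\le C\eta\sum_{|m|\le1/\eta}\exp\big(-cn^{-0.02}f(m)\big),$$
so at least $c\beta/\eta$ of these integers $m$ have $f(m)\le n^{0.2}$. Take a maximal family of disjoint translates of this set by integers in $[0,1/\eta]$. Since $\sqrt f$ is even and subadditive, we obtain a colouring of the integers in $[0,1/\eta]$, with $O(1/\beta)$ colours, such that $f(m-m')\le16n^{0.2}$ whenever $m$ and $m'$ have the same colour.

\smallskip\noindent\textbf{Claim:} For each integer $1\le m_*\le1/(H^2\eta)$ there is an integer $1\le m\le H$ such that $\|mm_*\theta\|\le n^{-2}$.

\smallskip
To prove the claim, let $k:=\lceil n^{0.1}\rceil$, and let $E$ be as in (T3). Classify the integers $0\le m\le H$ by the colours of $k^smm_*$ for $0\le s\le40$, and by the coordinates of $mm_*\theta$ in $E$, modulo $1$ and to accuracy $n^{-4}$. There are fewer than $H/2$ classes. Let $m\ge1$ be the difference of two integers in the same class, and set $\psi:=mm_*\theta$.

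All but $O(n^{0.4})$ indices $j\notin P$ satisfy $\|k^s\psi_j\|\le1/(2k)$ for every $s\le40$, and therefore satisfy $\|\psi_j\|\le n^{-4}$. The last bound also holds on $E$. Let $\psi'$ agree with $\psi$ on the coordinates where this bound fails, and vanish elsewhere. Then $\|N\psi'\|\le mm_*\eta+n^{-3}\le2n^{-3}$, so $\|\psi'\|\le20n^{-3}$ by (T3). This proves the claim.

Taking $m_*=1$, we find $m_0\le H$ and $\theta'\equiv m_0\theta\pmod1$ with $|\theta'|_\infty\le n^{-2}$. Hence $|N\theta'|_\infty=\|N\theta'\|\le H\eta$. If $|\theta'|_\infty\le H^4\eta$, then we are done. Otherwise, set $m_1:=\lceil1/|\theta'|_\infty\rceil\le2/(H^4\eta)$, and apply the claim with $m_*=m_0m_1$. We find $m\le H$ such that $mm_1\theta'$ is within $n^{-2}$ of an integer vector $w$ in each coordinate. Now $0<|w|_\infty\le3H$ and $|Nw|_\infty\le1/n+2H^{-2}<1$. So $w$ is a small kernel vector of $N$, which is a contradiction.
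\end{proof}

\begin{lemma}\label{lem:quadratic}
There is an absolute constant $C_0$ such that the following holds. Let $\Theta$ be a real symmetric matrix with $\|N\Theta\|\le\eta$, where $\eta>0$, and let $\exp(-n^{0.05})\le\beta\le\exp(-n^{0.01})$. Suppose that $\Pr(\|y^T\Theta y-\alpha\|\le\eta)\ge\beta$ for some $\alpha\in\R$. Then for every non-zero $w\in\Z^n$ there is an integer $1\le m\le\beta^{-C_0}$ with $\|m\Theta w\|\le\beta^{-C_0}|w|_1\eta$.
\end{lemma}

\begin{proof}
Split $[n]\setminus\{i\}$ into two parts uniformly at random. Let $d$ and $d'$ be the restrictions to these parts of the difference of two independent copies of $y$. Two applications of the Cauchy--Schwarz inequality, as in~\cite{CTV}, give
$$\Pr\big(\|d'\cdot2\Theta d\|\le4\eta\big)\ge\beta^4.$$
Outside an event of probability $\exp(-n^{0.9})$, the support of $d$ has size less than $n^{0.992}-1$. Given such a $d$, the vector $d'$ is as in Lemma~\ref{lem:linear}, with $P$ consisting of $i$ and the support of $d$. We apply that lemma to $2\Theta d$, with parameters $4n\eta$ and $\beta^4/2$, and take the most popular multiplier. This gives a fixed $1\le m_1\le\beta^{-O(1)}$ such that
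$$\Pr\big(\|2m_1\Theta d\|\le\beta^{-O(1)}\eta\big)\ge\beta^{O(1)}.$$
On this event $\|d\cdot2m_1\Theta w\|\le\beta^{-O(1)}|w|_1\eta$. Now apply Lemma~\ref{lem:linear} to $d$ and $2m_1\Theta w$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
For the first condition in~\eqref{eq:good}, set $\beta:=\exp(-n^{0.05})$, $H:=\beta^{-C_0}$ and $\eta:=H^{-3}$. We show that $|a|\ge\eta^2|A|_\infty$ with probability at least $1-\beta$.

If $|q|\le\eta|A|_\infty$, take $\Theta:=A/(2H|A|_\infty)$, and let $w$ be a basis vector that selects a largest entry of $A$. Then $\|N\Theta\|\le\eta$, and $\|m\Theta w\|\ge1/(2H)>H\eta$ for all $1\le m\le H$. By Lemma~\ref{lem:quadratic}, $\Pr(|a|\le\eta|A|_\infty)<\beta$.

If $|q|>\eta|A|_\infty$, take $\Theta:=A/q=N^{-1}$. Now $\sigma_1(N)\ge\eta/n$, so $|\det(N)|\ge e^n$ by (T2), and hence $|q|\ge\exp(n^{0.4})>H$ by (T1). Choose $w$ of order $|q|$ in $\cok(N)$, with $|w|_\infty\le n$. For $1\le m\le H$ the vector $m\Theta w$ lies in $N^{-1}\Z^n\setminus\Z^n$, so $\|m\Theta w\|\ge1/n>H|w|_1\eta$. By Lemma~\ref{lem:quadratic}, $\Pr(|a|\le\eta|q|)<\beta$.

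For the second condition, let $g\ge\exp(n^{0.02})$ divide the exponent of $\cT$. Then $g$ divides $q$, so $N\Theta$ is an integer matrix for $\Theta:=A/g$. Since the entries of $A$ are coprime, the Chinese remainder theorem provides $w$ such that $\Theta w$ has order $g$ modulo $1$. Lemma~\ref{lem:quadratic}, with $\eta$ sufficiently small, now gives
\begin{equation}\label{eq:divides}
\Pr(g\mid a)\le\max\big\{g^{-c},\exp(-n^{0.05})\big\}.
\end{equation}
At most $n^2$ prime powers divide $|\cT|$. So, outside an event of probability $n^2\exp(-cn^{0.05})$, no prime power exceeding $\exp(n^{0.05})$ divides both $a$ and the exponent of $\cT$. In that case
$$\log|\cT[a]|\le\sum_{p\mid a}\omega_p,$$
where $\omega_p:=\log|\cT[p^e]|$ and $p^e$ is the largest power of $p$ not exceeding $\exp(n^{0.05})$. We have $\omega_p\le n^{0.65}$ by (T1), and $\sum_p\omega_p\le n\log n$.

The primes $p\le n^{0.1}$ contribute at most $n^{0.75}$. Set $s:=\lceil n^{0.04}\rceil$, and sum $\omega_{p_1}\cdots\omega_{p_s}$ over ordered $s$-tuples of distinct primes that exceed $n^{0.1}$ and divide $a$. If $\sum_{p\mid a}\omega_p>n$, then this sum is at least $(n/2)^s$. By~\eqref{eq:divides}, its expectation is at most $(n\log n)^sn^{-cs/10}$. Markov's inequality bounds the probability of this event by $e^{-s}$, which completes the proof.
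\end{proof}

\subsection{Completing the proof}

It remains to compare~\eqref{eq:lower} with Lemma~\ref{lem:decode}.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $\ell<j\le L$ and $i:=n-j+1$, and let $O_j$ denote the entries of $B$ outside $I_j\times I_j$. Let $N$ be a conditionally independent copy of $B$ given $O_j$, and let $p_j$ be the probability that $(N-B)e_i$ is not good for $(N,i)$.

Given $B$, the corner $N_{I_j\times I_j}$ has entropy at least $\binom{j+1}2\log2-\Delta$. Its mutual information with $B$ is therefore at most $\Delta$. Since $\cY$ and the $g_j$ are functions of $B$, Lemma~\ref{lem:decode} gives
\begin{equation}\label{eq:upper}
\HH\big(g_j\mid\cY,g_1,\ldots,g_{j-1}\big)\le\Delta+\log(2\Omega)+O(p_j\,n\log n).
\end{equation}

To bound $p_j$, let $r\in\{0,1\}^{I_j}$ be the restriction to $I_j$ of the $i$th row of $B$, and set $\delta_j:=j\log2-\HH(r\mid O_j)$. Since $O_{j-1}=(O_j,r)$, the chain rule gives $\sum_j\delta_j\le\Delta$. Moreover, $\delta_j$ is the relative entropy of $(N,r)$ with respect to the pair in which $r$ is replaced by an independent uniform vector.

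Consider the latter pair. Since $S_x$ is invariant under permutations of the indices, we may regard $I_{j-1}$ as a uniformly random $(j-1)$-subset of $[n]\setminus\{i\}$. A binomial random subset of density $2\gamma:=(j-1)/(n-1)$ has size $j-1$ with probability at least $1/n$. By Lemma~\ref{lem:good}, the resulting vector therefore fails to be good with probability at most $\pi:=n\exp(-n^{0.03})$. Applying the data processing inequality to this event, we obtain $p_j\log(1/\pi)\le\delta_j+\log2$, and hence
$$\sum_jp_j=O\big((\Delta+L)n^{-0.03}\big)\le\ell.$$

Now sum~\eqref{eq:upper}, and bound each of the first $\ell$ terms of~\eqref{eq:lower} by $O(n\log n)$. Since $L\ge\ell\log n$, we find that
$$\Delta\ge\frac n2\log n-\log\Omega-O(n).$$
This is the required bound in both cases.
\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{lem:typical} and~\ref{lem:small}}\label{app:typical}

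We will use two facts about the empirical spectral distribution $\nu$ of $M_a/\sqrt a$. By a theorem of Bai~\cite{Bai}, the Kolmogorov distance between $\Ex[\nu]$ and the semicircle law is $O(a^{-1/4})$. By a theorem of Guionnet and Zeitouni~\cite[Theorem~1.1]{GZ}, if $f$ is convex and $\lambda$-Lipschitz and $\delta\ge C\lambda/a$, then $\int f\,d\nu$ differs from its mean by more than $\delta$ with probability at most $4\exp(-ca^2\delta^2/\lambda^2)$.

\begin{proof}[Proof of Lemma~\ref{lem:typical}]
For (T1) we argue as in~\cite{OAI}. Over any field, a symmetric $a\times a$ matrix of corank $j$ has an invertible principal submatrix of size $a-j$, and the complementary $j\times j$ block is determined by the other entries. Corank $j$ therefore has probability at most $2^{n-j^2/2}$. Primes exceeding $n^{n/2}$ give the same rank as the rationals. A union bound over $j$, the submatrices, the rationals and the smaller primes shows that (T1) fails with probability at most $\exp(-cn^{1.2})$.

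For (T2), note that if $Q$ has size $a$, then $2Q$ differs from a copy of $M_a$ by a matrix of rank one. Set $\delta:=n^{-1/5}$. Let $f(s)$ equal $1$ for $|s|\le j/\sqrt{an}$, and decrease linearly to $0$ over a further distance $\delta$. Then $f$ is a difference of two convex $\delta^{-1}$-Lipschitz functions, and the semicircle density is at most $1/\pi$. So, with probability $1-\exp(-cn^{1.2})$, at most $2j/\pi+O(n^{0.8})<j$ eigenvalues of $Q$ have absolute value at most $j/(2\sqrt n)$. Now take a union bound over $j$ and $Q$.

Suppose that (T3) fails, and set $k:=\lfloor(\log n)^2\rfloor$. If $\|B\theta\|<\|\theta\|/10$, then a suitable integer multiple of $\theta$ has $\|\theta\|\ge1/4$ and $\|B\theta\|\le1/20$. Rounding to multiples of $n^{-2}$, we can thus choose in turn vectors $\theta^1,\ldots,\theta^k$ and indices $j_1,\ldots,j_k$ with the following properties: $\theta^s$ has at most $n^{0.995}$ non-zero entries, vanishes at $j_1,\ldots,j_{s-1}$, and satisfies $\|\theta^s_{j_s}\|\ge1/5$ and $\|B\theta^s\|<1/10$. There are $e^{o(kn)}$ such systems modulo $1$. At least $n/2$ rows are indexed outside all of the supports. Each of these independently satisfies the $k$ conditions with probability at most $2^{-k}$, as we see by revealing its entries at $j_k,\ldots,j_1$ last, in this order. So (T3) fails with probability at most $e^{-ckn}$.
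\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
Let $v$ be such a kernel vector. Choose a set $I$ of $m:=\lceil\sqrt n\rceil$ indices in its support; there are $e^{o(n)}$ choices for $I$ and $v_I$. Reveal the principal submatrix $Q$ on $I^c$, which we may assume satisfies the bounds in (T1) and (T2). Let $\widetilde Q=Q+t\Pi$ be given by Lemma~\ref{lem:regularise}, applied to $Q$ alone, and set $G:=\cok(\widetilde Q)$. There are $e^{o(n)}$ choices for $v_J$.

Let $X$ be the block $I^c\times I$ of $B_n$. The equation $Qv_{I^c}+Xv_I=0$ now prescribes the class of $Xv_I$ in $G$. The characters of $G$ are given by $\theta\in\widetilde Q^{-1}\Z^{n-m}/\Z^{n-m}$, and $|\cos(\pi s)|\le\exp(-\pi\|s\|^2)$. By Fourier inversion and H\"older's inequality, the prescribed class has probability at most
$$\frac1{|G|}\sum_\theta\prod_{j\in I}\prod_{i\notin I}|\cos(\pi v_j\theta_i)|\le\max_{j\in I}\frac{|G[v_j]|}{|G|}\sum_{z\in\Z^{n-m}}\exp\big(-\pi m|\widetilde Q^{-1}z|_2^2\big).$$
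Here $|G[v_j]|\le\exp(n^{0.92})$. Let $R$ be obtained from $\sqrt m\,\widetilde Q^{-1}$ by reducing every singular value that exceeds $1$ to $1$. Jensen's inequality on the unit cube centred at each $z$ shows that the last sum is at most
$$e^{\pi n/12}\int\exp\big(-\pi|Rz|_2^2\big)\,dz=e^{\pi n/12}\prod_j\max\big\{1,\sigma_j(\widetilde Q)/\sqrt m\big\}.$$
The probability is therefore at most $e^{O(n)}\prod_j\max\{1/\sigma_j(\widetilde Q),1/\sqrt m\}$. All but $n^{0.82}$ of the singular values exceed $\sqrt m$, and all are at least $n^{-7}$, so this is at most $e^{O(n)}m^{-n/2}$.
\end{proof}

\section{The asymptotic expansion}

\begin{proof}[Proof of Corollary~\ref{cor:expansion}]
Fix $k$ and $d$ with $\rho_k<\varepsilon$ and $2^{-d}<\varepsilon$. Call a non-zero integer vector \emph{short} if it has fewer than $k$ non-zero entries, each of absolute value at most $k!$. Every kernel vector is a combination of kernel vectors of minimal support contained in its own. If such a minimal support has size less than $k$, then the vector is proportional to a short one, by Cramer's rule. Let $V$ be the span of the short kernel vectors of $M_n$. By Theorem~\ref{thm:kernel},
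$$\Pr\big(\det(M_n)=0\big)=\Pr(V\ne0)+O\big(e^{o(n)}\rho_k^{\,n}\big).$$

If a subspace $U$ is supported on exactly $s$ coordinates, then
\begin{equation}\label{eq:subspace}
\Pr\big(U\subset\ker(M_n)\big)=c_U\lambda_U^{\,n-s}.
\end{equation}
Here $c_U$ is the probability that the corresponding $s\times s$ block annihilates $U$, and $\lambda_U$ is the probability that a random sign vector is orthogonal to $U$. Since $\dim U$ coordinates of a vector in $U^\perp$ are determined by the others, $\lambda_U\le2^{-\dim U}$. In particular, $\Pr(\dim V\ge d)=O(n^{kd}2^{-dn})$.

Let $\mathcal V$ be the family of non-zero subspaces spanned by fewer than $d$ short vectors. Define integers $m(U)$ by requiring that $\sum_{U'\in\mathcal V,\,U'\subset U}m(U')=1$ for each $U\in\mathcal V$. The sum of $m(U)$ over those $U\in\mathcal V$ that lie in $\ker(M_n)$ is always $O(n^{kd})$, and it equals the indicator of $\{V\ne0\}$ when $\dim V<d$. Hence
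$$\Pr(V\ne0)=\sum_{U\in\mathcal V}m(U)\,\Pr\big(U\subset\ker(M_n)\big)+O(\varepsilon^n).$$
Each set of $s$ coordinates supports the same finite list of subspaces, so by~\eqref{eq:subspace} this sum has the claimed form.

For the first two terms, take $k=5$, so that $\rho_k=5/16$. By Sperner's theorem, and since solutions come in opposite pairs, a line $U$ supported on at most four coordinates has $\lambda_U\le1/4$ unless it is spanned by a vector with two or four non-zero entries, all equal to $\pm1$. Two distinct short lines both lie in the kernel with probability $O(4^{-n})$. By the Bonferroni inequalities, it therefore suffices to sum~\eqref{eq:subspace} over these two families.

There are $2\binom n2$ lines of the first kind, each with $\lambda_U=1/2$ and $c_U=1/4$. There are $8\binom n4$ of the second kind, each with $\lambda_U=3/8$ and $c_U=18/2^{10}$. Indeed, a symmetric $4\times4$ matrix with entries in $\{0,1\}$ and all row sums equal to $2$ describes a $4$-cycle (three ways), a path with a loop at each end (twelve ways), or two such paths (three ways). The two families contribute $n(n-1)2^{-n}$ and $\frac{64}9\binom n4(3/8)^n$ respectively.
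\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} R.~Arratia and S.~DeSalvo, On the singularity of random Bernoulli matrices: novel integer partitions and lower bound expansions, \emph{Ann. Comb.} \textbf{17} (2013).

\bibitem{Bai} Z.~D.~Bai, Convergence rate of expected spectral distributions of large random matrices. Part I. Wigner matrices, \emph{Ann. Probab.} \textbf{21} (1993).

\bibitem{Bu} B.~Bukh, Sums of dilates, \emph{Combin. Probab. Comput.} \textbf{17} (2008).

\bibitem{CJMS} M.~Campos, M.~Jenssen, M.~Michelen and J.~Sahasrabudhe, The singularity probability of a random symmetric matrix is exponentially small, \emph{J. Amer. Math. Soc.} \textbf{38} (2025).

\bibitem{CMMM} M.~Campos, L.~Mattos, R.~Morris and N.~Morrison, On the singularity of random symmetric matrices, \emph{Duke Math. J.} \textbf{170} (2021).

\bibitem{CTV} K.~Costello, T.~Tao and V.~Vu, Random symmetric matrices are almost surely nonsingular, \emph{Duke Math. J.} \textbf{135} (2006).

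\bibitem{E} P.~Erd\H{o}s, On a lemma of Littlewood and Offord, \emph{Bull. Amer. Math. Soc.} \textbf{51} (1945).

\bibitem{FJ} A.~Ferber and V.~Jain, Singularity of random symmetric matrices: a combinatorial approach to improved bounds, \emph{Forum Math. Sigma} \textbf{7} (2019).

\bibitem{GGMT} W.~T.~Gowers, B.~Green, F.~Manners and T.~Tao, On a conjecture of Marton, \emph{Ann. of Math.} \textbf{201} (2025).

\bibitem{GZ} A.~Guionnet and O.~Zeitouni, Concentration of the spectral measure for large matrices, \emph{Electron. Commun. Probab.} \textbf{5} (2000).

\bibitem{H} G.~Hal\'asz, Estimates for the concentration function of combinatorial number theory and probability, \emph{Period. Math. Hungar.} \textbf{8} (1977).

\bibitem{HSW} X.~Hu, Z.~Song and X.~Wu, Sharp singularity asymptotics for discrete random matrices, arXiv:2609.39463.

\bibitem{KKS} J.~Kahn, J.~Koml\'os and E.~Szemer\'edi, On the probability that a random $\pm1$-matrix is singular, \emph{J. Amer. Math. Soc.} \textbf{8} (1995).

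\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik, Random walks on discrete groups: boundary and entropy, \emph{Ann. Probab.} \textbf{11} (1983).

\bibitem{K} J.~Koml\'os, On the determinant of $(0,1)$ matrices, \emph{Studia Sci. Math. Hungar.} \textbf{2} (1967).

\bibitem{N} H.~H.~Nguyen, Inverse Littlewood--Offord problems and the singularity of random symmetric matrices, \emph{Duke Math. J.} \textbf{161} (2012).

\bibitem{OAI} OpenAI, The sharp exponential rate of singularity for symmetric Bernoulli matrices, preprint, October 2026, \url{https://github.com/openai/math}.

\bibitem{Tao} T.~Tao, Sumset and inverse sumset theory for Shannon entropy, \emph{Combin. Probab. Comput.} \textbf{19} (2010).

\bibitem{T} K.~Tikhomirov, Singularity of random Bernoulli matrices, \emph{Ann. of Math.} \textbf{191} (2020).

\bibitem{V} R.~Vershynin, Invertibility of symmetric random matrices, \emph{Random Structures Algorithms} \textbf{44} (2014).

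\bibitem{Vu} V.~Vu, Recent progress in combinatorial random matrix theory, \emph{Probab. Surv.} \textbf{18} (2021).

\end{thebibliography}

\end{document}
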